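\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{The onset of chaos for delay differential equations\\ with unimodal feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine where chaos begins for equations $x'(t)=-x(t)+f(x(t-\tau))$ with unimodal feedback. Up to the parameter at which the map $f$ has a superstable 2-cycle, the Poincar\'e--Bendixson theorem excludes chaos for every delay. We prove that immediately beyond this parameter the equation has positive topological entropy for an unbounded open set of delays, although the 2-cycle of $f$ is still attracting. For the Mackey--Glass nonlinearity $f(\xi)=r\xi/(1+\xi^n)$ it follows that chaos occurs for some $r$ and $\tau$ if and only if $n>2$, and the infimum of the chaotic values of $r$ is given by an explicit equation. For Nicholson's blowflies equation the infimum is $9.549\ldots$. The chaotic solutions consist of many transition layers. Their distances obey a quadratic system of ordinary differential equations that does not depend on $f$, and we show that this system has a horseshoe.
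\end{abstract}

\section{Introduction}

A population that decays at a constant rate and is produced with a time lag is commonly modelled by $y'(t)=-ay(t)+bh(y(t-\sigma))$. Measuring time in units of $1/a$ gives
\begin{equation}\label{E}\tag{$E$}
x'(t)=-x(t)+f(x(t-\tau))
\end{equation}
with $\tau=a\sigma$, $f=rh$ and $r=b/a$. The best known unimodal examples are
\begin{equation}\label{proto}
f(\xi)=\frac{r\xi}{1+\xi^n}\quad(n>1)\qquad\text{and}\qquad f(\xi)=r\xi e^{-\xi}.
\end{equation}
They give the Mackey--Glass equation \cite{MG} and Nicholson's blowflies equation \cite{GBN}. We call \eqref{E} \emph{chaotic} if its semiflow has positive topological entropy on a compact invariant set of strictly positive functions.

Strictly monotone feedback cannot produce chaos, by the Poincar\'e--Bendixson theorem of Mallet-Paret and Sell \cite{MPS}. For unimodal $f$, R\"ost and Wu \cite{RW} and Liz and R\"ost \cite{LR} found conditions under which all solutions enter a domain where $f$ is monotone. Outside this regime, simulations have long indicated chaos; see the survey \cite{Wa}. Lani-Wayda \cite{LW} proved it for specially designed nonlinearities. Bartha, Krisztin and V\'igh \cite{BKV} and Benedek, Krisztin and Szczelina \cite{BKS} obtained stable periodic orbits of complicated shape for large $n$, and connecting orbits were found in \cite{BK}. A proof of chaos for the prototype nonlinearities is named as a goal in \cite{BKS}. Recently H\'enot, Lessard and Mireles James \cite{HLM} gave a computer-assisted proof of chaos in the Mackey--Glass equation near the point $n=9.65$, $r=2$, $\tau=1.827\ldots$.

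These results leave open which nonlinearities can produce chaos at all. One might expect the answer to be tied to chaos of the interval map $f$, which is the formal limit of \eqref{E} as $\tau\to\infty$. We show that chaos starts much earlier, exactly where the monotone theory ends.

\begin{theorem}\label{thm:proto}
The Mackey--Glass equation with $n\le2$ is not chaotic for any $r>0$, $\tau>0$. For $n>2$ let
\[
r_*=\frac{n\rho_*}{n-1},\qquad\text{where }\rho_*>1\text{ solves }\ \rho^n+n-1=n\rho^2 .
\]
For Nicholson's equation let $r_*=9.549\ldots$ be the root of $r^2=e^{1+r/e}$ in $(e,\infty)$. In both cases the following hold.
\begin{itemize}
\item[(1)] If $r\le r_*$, then \eqref{E} is not chaotic for any $\tau>0$.
\item[(2)] There is a $\delta>0$ such that, for every $r\in(r_*,r_*+\delta)$, Equation \eqref{E} is chaotic for all $\tau$ in an unbounded open set.
\end{itemize}
\end{theorem}

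For example, $r_*=\frac32(1+\sqrt3)$ for $n=3$, and $r_*=4/\sqrt3$ for $n=4$. At $r=r_*$ the critical point of $f$ has period two. Statement (1) follows from the ideas of \cite{MPS,RW}. Statement (2) is the new part, and it is a case of a general result. Let $I\subset(0,\infty)$ be a compact interval with $\xi_1<\xi_2$ in its interior, and assume:
\begin{itemize}
\item[(F)] $f_*\in C^\infty(I)$, $f_*(\xi_1)=\xi_2$, $f_*(\xi_2)=\xi_1$, $f_*'(\xi_1)=0$, and $f_*'<0$ on $(\xi_1,\xi_2]$. The map $f_*\circ f_*$ has exactly one fixed point $\xi_0$ in $(\xi_1,\xi_2)$, and $f_*'(\xi_0)<-1$.
\end{itemize}
Every $f$ that is $C^1$-close to $f_*$ has a 2-cycle $x_1,x_2$ near $\xi_1,\xi_2$. Its multiplier is $\mu=f'(x_1)f'(x_2)$.

\begin{theorem}\label{thm:main}
Suppose that (F) holds. If $f\in C^\infty(I)$ is sufficiently close to $f_*$ in the $C^1$-norm and $\mu<0$, then \eqref{E} is chaotic for all $\tau$ in an unbounded open set.
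\end{theorem}

The chaotic solutions switch $M$ times per delay interval between $x_1$ and $x_2$. For $\mu<0$ the transition layers have oscillating tails. The speed of a layer, as a function of its distance from the preceding one, therefore has extrema. Near such an extremum the influence of the second preceding layer becomes equally important, and the rescaled distances obey
\begin{equation}\label{L}\tag{$L$}
X_k'=V_k-V_{k+1},\qquad V_k=X_k^2+X_{k+1},\qquad k\in\Z/M\Z .
\end{equation}
This system is the same for all $f$, and it preserves $\sum X_k$. By a \emph{horseshoe} of a flow we mean a hyperbolic invariant set that is a suspension of the full shift on two symbols. The following property is central.
\begin{itemize}
\item[(H)] For some odd $M$, System \eqref{L} has a horseshoe in a hyperplane $\sum X_k=\mathrm{const}$.
\end{itemize}

Section \ref{sec2} studies a single layer. Section \ref{sec3} derives both theorems from (H). Sections \ref{sec4} and \ref{sec5} prove (H). The equilibria of \eqref{L} are periodic orbits of a quadratic map. Near equilibria that pass six times close to its critical point, \eqref{L} reduces to a chain of six Riccati equations, and this chain has a triple zero eigenvalue. The only numerical input consists of a few short orbits of the quadratic map, which can be checked with a pocket calculator.

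Several ingredients come from earlier work. The layers are those of \cite{MPN,CLM}. The slow motion of layers goes back to Carr and Pego \cite{CP}, and it was studied for delay equations in \cite{Ni,GMP}. Our matching of layers follows Shilnikov \cite{Sh} and Lin \cite{Lin}. Turaev and Zelik \cite{TZ} obtained chaos from weakly interacting solitons in Ginzburg--Landau equations. The horseshoe near a triple zero eigenvalue is due to Ib\'a\~nez and Rodr\'iguez \cite{IR}.

We do not claim that the chaotic sets are attractors. The delays obtained are large, and they fill short intervals. Whether (2) holds for every $r>r_*$ is not decided here.

\section{Preliminary results}\label{sec2}

Assume (F). For $u=(u_1,u_2)$ put $Ju=(u_2,u_1)$ and $F(u)=(f(u_2),f(u_1))$, and let $P=(x_1,x_2)$. A \emph{layer} is a solution $\phi$ of
\begin{equation}\label{layer}
u'(t)=-u(t)+F(u(t+s))
\end{equation}
for some $s=s_0>0$, with $\phi(-\infty)=P$ and $\phi(\infty)=JP$. We use the following result of \cite[Section 4]{MPN} and \cite{CLM}, stated in reversed time. Suppose that a smooth decreasing map interchanges the endpoints of an interval, has an interior fixed point with derivative less than $-1$, and has no other 2-cycle. Then there is a layer with monotone components. This applies to $f_*$.

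Let $C_b$ denote the bounded continuous functions on $\R$, with the supremum norm. Define
\begin{gather*}
(Kg)(t)=\int_{-\infty}^te^{\theta-t}g(\theta)\,d\theta,\qquad
L_ig=K\big[(f'(\phi_i)g)(\cdot+s_0)\big],\qquad
Q_ig=g-\frac{g(0)}{\phi_i'(0)}\phi_i',\\
\cL(\psi,\sigma)=\psi'+\psi-DF(\phi(\cdot+s_0))\big[\psi(\cdot+s_0)+\sigma\phi'(\cdot+s_0)\big].
\end{gather*}
Then $L_1\phi_1'=\phi_2'$ and $L_2\phi_2'=\phi_1'$. The operator $\cL$ is the linearization of \eqref{layer} with respect to $(u,s)$.

\begin{proposition}\label{p:gap}
If $f$ is $C^1$-close to $f_*$, then \eqref{layer} has a solution $(\phi,s_0)$ uniformly close to the layer of $f_*$, with $\phi_1'(0)\phi_2'(0)\neq0$ and the following properties.
\begin{itemize}
\item[(i)] For some $k_0$, the operators $(Q_1L_2Q_2L_1)^{k_0}$ and $(Q_2L_1Q_1L_2)^{k_0}$ have norm at most $1/4$ on $C_b$.
\item[(ii)] For each $g\in C_b(\R,\R^2)$, the problem $\cL(\psi,\sigma)=g$, $\psi_1(0)=0$ has a unique solution with bounded $\psi$.
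\end{itemize}
\end{proposition}

\begin{proof}
First let $f=f_*$. The integrated equation $\phi=K[F(\phi(\cdot+s_0))]$ shows that $\phi_1<\xi_2$ and $\phi_2>\xi_1$. It also shows that $t_1=\inf\{t:\phi_1(t)>\xi_1\}$ and $t_2=\inf\{t:\phi_2(t)<\xi_2\}$ satisfy $t_1=t_2-s_0$ and $t_2=t_1-s_0$. Thus both are $-\infty$, and $f'(\phi_i)<0$ everywhere.

Hence $T=L_2L_1$ is an integral operator whose kernel is positive for $\theta<t+2s_0$ and zero otherwise. From $T\phi_1'=\phi_1'$ we get $\phi_1'>0$, and then $\phi_2'<0$. At each end of $\R$ one of the factors $f'(\phi_1),f'(\phi_2)$ tends to zero. So $T$ is compact from $C_b$ into the space $C_0$ of functions vanishing at infinity.

By the Krein--Rutman theorem, the spectral radius of $T$ has a positive eigenmeasure $\nu$. The form of the kernel gives $\nu$ full support. Since $\nu(\phi_1')>0$, the spectral radius is 1. If $g$ is an eigenfunction for an eigenvalue of modulus 1, then $|g|\le T|g|$, and applying $\nu$ gives equality. So $g$ has constant argument. Therefore 1 is the only such eigenvalue, and its eigenspace is one-dimensional. It is algebraically simple because $\nu(\phi_1')>0$.

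It follows that $(Q_1L_2Q_2L_1)^k=Q_1T^k\to0$ in norm, and likewise for the other product. This gives (i), with $1/8$ in place of $1/4$. The equation in (ii) reads
\[
\psi-(L_2\psi_2,L_1\psi_1)-\sigma\phi'=Kg,
\]
so (ii) follows from the simplicity of the eigenvalue.

The map $(u,s)\mapsto K[F(u(\cdot+s))]$ is $C^1$ on bounded uniformly continuous functions. By (ii) and the implicit function theorem, the solution persists for $f$ near $f_*$. The operators $L_i,Q_i$ vary continuously in norm, so (i) and (ii) persist as well.
\end{proof}

Fix $\beta=10^4$. For $f_*$ the matrix $DF(P)$ is nilpotent. We can therefore choose a norm on $\R^2$ and a ball around $P$ on which $\|DF\|\le\eps_0$ for all $f$ close to $f_*$. Here $\eps_0e^{\beta s}\le10^{-2}$ for all $s$ near $s_0$. Near $JP$ we use the reflected norm and ball. From now on such an $f$, with $\mu<0$, is fixed.

\begin{lemma}\label{l:local}
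Let $u$ be bounded, and let $|u'(t)+u(t)|\le\eps_0|u(t+s)|+g(t)$ on an interval $\mathcal I$.
\begin{itemize}
\item[(a)] If $\mathcal I=(-\infty,t_0]$ and $g=O(e^{\gamma t})$ with $0<\gamma\le\beta$, then $u=O(e^{\gamma t})$.
\item[(b)] If $\mathcal I=[t_0,\infty)$ and $g=O(e^{-\gamma t})$ with $0<\gamma\le3/4$, then $u=O(e^{-\gamma t})$.
\item[(c)] If $\mathcal I=[t_0,t_1]$, $u(t_0)=0$, $|u|\le1$ and $g\le\delta$, then $|u(t)|\le2\delta+e^{-\beta(t_1-t)}$ on $\mathcal I$.
\item[(d)] If $\mathcal I=[t_0,\infty)$, $g=0$ and $u=O(e^{-5t/4})$, then $u=0$ on $\mathcal I$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (c), let $m(t)$ be the supremum of $|u|$ to the left of $t$. Variation of constants gives $m(t)\le\eps_0m(t+s)+O(e^{\gamma t})$ and $m(t)\le\eps_0m(t+s)+\delta$, respectively. Iterate these inequalities. In (b), the operator $u\mapsto\eps_0\int_{t_0}^te^{\theta-t}u(\theta+s)\,d\theta$ has norm at most $4\eps_0$, both without a weight and with the weight $e^{\gamma t}$. In (d), integrate from $t$ to $\infty$. The resulting operator has norm at most $4\eps_0$ with the weight $e^{5t/4}$.
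\end{proof}

In particular, $\phi$ is a layer. It converges, with all derivatives, like $e^{\beta t}$ at $-\infty$ and at least like $e^{-3t/4}$ at $\infty$.

The characteristic equation at $P$ is $(1+\lambda)^2=\mu e^{2s_0\lambda}$. By Rouch\'e's theorem it has two roots $\lambda,\bar\lambda$ with $|1+\lambda|\le10^{-2}$. They are \emph{not real}, because $\mu<0$. Put $\alpha=-\re\lambda\in[0.99,1.01]$. Let $\mathbf v\in\C^2$ be an eigenvector for $\lambda$, and set
\[
\Theta_w(t)=\re\,(we^{\lambda t}\mathbf v)\qquad(w\in\C).
\]
For each $t$, the map $w\mapsto\Theta_w(t)$ is a real isomorphism onto $\R^2$. By (c), the $\Theta_w$ are the only solutions of the linearized equation at $P$ that are bounded on $[0,\infty)$. A forcing term $O(e^{-3t/2})$ admits a particular solution $O(e^{-5t/4})$, obtained by the contraction in (d). Hence, as $t\to\infty$,
\begin{equation}\label{tail}
J\phi=P+\Theta_{z_0}+O(e^{-5t/4}),\qquad J\psi=\Theta_{z(\psi)}+O(e^{-5t/4})
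\end{equation}
for some $z_0,z(\psi)\in\C$. Here $\psi$ is any solution of $\cL(\psi,0)=0$ on $\R$ that is bounded on $[0,\infty)$. The first expansion may be differentiated. By (d) and the backward method of steps, the map $\psi\mapsto z(\psi)$ is injective. In particular $\lambda z_0=z(\phi')\neq0$.

The next result describes the response of a layer to a tail $\Theta_w$ arriving from the left.

\begin{proposition}\label{p:resp}
There is a real-linear map $w\mapsto(\psi_w,\ell(w))$ such that $\cL(\psi_w,\ell(w))=0$, the first component of $\psi_w(0)$ vanishes, $\psi_w$ is bounded on $[0,\infty)$, and
\[
\psi_w(t)=\Theta_w(t)+O(|w|e^{(\beta-2)t})\qquad(t\to-\infty).
\]
The functional $\ell$ is not zero. If $w\neq0$ and $\ell(w)=0$, then $z(\psi_w)\notin\R\lambda z_0$.
\end{proposition}

\begin{proof}
Let $\chi$ be smooth, equal to 1 for $t\le-1$ and to 0 for $t\ge0$. The function $\cL(\chi\Theta_w,0)$ is $O(|w|e^{(\beta-2)t})$ at $-\infty$ and vanishes for $t\ge0$. Remove it by Proposition \ref{p:gap}(ii), and apply Lemma \ref{l:local}(a) to the correction.

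If $\ell$ were zero, then $\phi'$ and the $\psi_w$ would span a three-dimensional space on which the map $z$, with values in $\C$, is injective. This is impossible. The last statement also follows from injectivity, since $\psi_w$ and $\phi'$ are independent.
\end{proof}

\begin{proposition}\label{p:family}
For large $L$ and $|w|\le e^{-3L}$ there are $\Phi(t;w)$ and $s(w)$, of class $C^2$, such that $\Phi(\cdot;w)$ solves \eqref{layer} with $s=s(w)$ for $t\ge-L-1$. For these $t$,
\begin{gather*}
\Phi(t;0)=\phi(t),\quad s(0)=s_0,\qquad \partial_w\Phi(t;0)w=\psi_w(t),\quad s'(0)=\ell,\\
|\partial_t^j\partial_w^k\Phi|\le Ce^{2kL}e^{-|t|/2}\quad(j\le2,\ k=1,2),\qquad |s''|\le Ce^{4L},
\end{gather*}
where $C$ does not depend on $L$.
\end{proposition}

\begin{proof}
Let $Y^k_\gamma$ be the space of $C^k$ functions whose derivatives up to order $k$ are $O(e^{-\gamma|t|})$. By Proposition \ref{p:gap}(ii) and Lemma \ref{l:local}(a),(b), $\cL$ is an isomorphism from $\{\psi\in Y^{k+1}_\gamma:\psi_1(0)=0\}\times\R$ onto $Y^k_\gamma$ for $0<\gamma\le3/4$.

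Consider \eqref{layer} with an added forcing term $g$ and the condition $u_1(0)=\phi_1(0)$. The substitution $t\to ts/s_0$ fixes the advance, so that the implicit function theorem applies in $Y^6_{2/3}$. The substitution is $C^2$ in $s$ at the cost of three derivatives and an arbitrarily small part of the weight. We obtain a $C^2$ map $g\mapsto(u-\phi,s)$ from a neighbourhood of 0 in $Y^8_{3/4}$ into $Y^3_{1/2}\times\R$, with derivative $\cL^{-1}$ at 0.

Let $\chi_L$ be a translate of a fixed smooth function, equal to 0 for $t\le-L-2$ and to 1 for $t\ge-L-1$. Take $g=\cL(\chi_L\psi_w,\ell(w))$. This $g$ is linear in $w$, vanishes for $t\ge-L-1$, and has norm at most $Ce^{2L}|w|$. The corresponding $(u,s)$ has all the stated properties.
\end{proof}

\section{Chaotic solutions}\label{sec3}

\begin{theorem}\label{thm:red}
If (H) holds, then so does Theorem \ref{thm:main}.
\end{theorem}

\begin{proof}
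Choose $\theta_0$ such that $\hat z=z_0e^{i\theta_0}$ satisfies $\ker\ell=\R\lambda\hat z$. Put
\[
\hat z_1=z(\psi_{\lambda\hat z})e^{i\theta_0},\qquad \kappa_1=\tfrac12\ell(\lambda^2\hat z),\qquad\kappa_2=\ell(\hat z_1).
\]
Then $\kappa_1\ne0$ because $\lambda\notin\R$, and $\kappa_2\neq0$ by Proposition \ref{p:resp}. Let $\bar D\to\infty$ along the sequence for which
\[
e^{\lambda\bar D}=\eta e^{i\theta_0},\qquad\eta=e^{-\alpha\bar D},
\]
and set $L=\bar D/1000$. Then $e^{10L}\le\eta^{-1/50}$ and $e^{-\beta L/2}\le\eta^4$. All symbols $o$ and $O$ in this proof refer to this limit.

\medskip
{\it Step 1:} Matching two layers.

Let $|D-\bar D|\le1$ and $|w|\le\eta^{9/10}$. Define $E$ and $H$ by
\[
\Phi(-L;w)=P+\Theta_{E(w)}(-L),\qquad J\Phi(D-L;w)=P+\Theta_{H(D,w)}(-L).
\]
By Propositions \ref{p:resp} and \ref{p:family}, $E(0)$ and $E'(0)-\mathrm{id}$ are $O(\eta^4)$, and $E''=O(\eta^{-1/50})$. The first and second derivatives of $H$ that involve $w$ are $O(\eta^{9/20})$. At $w=0$, the function $H$ and its derivatives are given by \eqref{tail}. Consequently the matching condition
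\begin{equation}\label{match}
\Phi(-L;\tilde w)=J\Phi(D-L;w)
\end{equation}
has the $C^2$ solution $\tilde w=Z(D,w)=E^{-1}(H(D,w))$, and
\begin{gather}
\partial_D^jZ=\lambda^jz_0e^{\lambda D}+o(\eta)\qquad(j=0,1,2),\label{Z1}\\
|\partial_wZ|+|\partial_D\partial_wZ|+|\partial_w^2Z|\le\eta^{2/5},\label{Z2}\\
\partial_wZ\cdot v=z(\psi_v)e^{\lambda D}+o(\eta)|v|\qquad(v\in\ker\ell).\label{Z3}
\end{gather}

\medskip
{\it Step 2:} The speeds of the layers.

By \eqref{Z2}, $Z(D,\cdot)$ has a fixed point $w(D)=O(\eta)$. The function
\[
D\mapsto s'(w(D))\,\partial_DZ(D,w(D))=\ell(\lambda z_0e^{\lambda D})+o(\eta)
\]
has a zero $D_*=\bar D+o(1)$, since its leading term has a simple zero at $\bar D$. Put $w_*=w(D_*)$, $s_*=s(w_*)$ and $\omega=\partial_DZ(D_*,w_*)$. Then $\omega=\eta(\lambda\hat z+o(1))$ and $s'(w_*)\omega=0$. Thus $\omega$ lies within $O(\eta^{19/10})$ of $\ker\ell$. Now \eqref{Z2} and \eqref{Z3} give
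\[
\partial_wZ(D_*,w_*)\,\omega=\eta^2(\hat z_1+o(1)).
\]

Fix $R>0$, and let $D_i=D_*+\eta d_i$ with $|d_i|\le R$, $i\in\Z$. By \eqref{Z2}, the recursion $w_i=Z(D_i,w_{i-1})$ has a unique solution with $|w_i|\le\eta^{9/10}$. It is Lipschitz in $(D_i)$ with constant $O(\eta)$, so $w_i-w_*=O(\eta^2)$. By Taylor's formula, $r_i=w_i-w_*-\eta d_i\omega$ satisfies
\[
r_i=\eta^3\big(\tfrac12\lambda^2\hat z\,d_i^2+\hat z_1d_{i-1}\big)+O(\eta^{2/5})|r_{i-1}|+o(\eta^3).
\]
Hence $r_i=O(\eta^3)$, and the middle term is $o(\eta^3)$. Since $s'(w_*)\omega=0$, we obtain
\begin{equation}\label{speed}
s_i:=s(w_i)=s_*+\eta^3\big(\kappa_1d_i^2+\kappa_2d_{i-1}+o(1)\big).
\end{equation}

\medskip
{\it Step 3:} Approximate solutions.

Let $M$ be the odd number in (H), and put
\begin{equation}\label{tau}
\tau=MD_*-s_*+\eta\Sigma,
\end{equation}
where the constant $\Sigma$ is chosen in Step 5. Call a sequence $y=(y_i)_{i\in\Z}$ \emph{admissible} if
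\[
y_i-y_{i-1}=D_*+\eta d_i,\qquad|d_i|\le R,\qquad|y_{i+M}-y_i-\tau-s_*|\le R\eta^3 .
\]
Then $D_{i+M}-D_i=O(\eta^3)$, and so $w_{i+M}-w_i=O(\eta^4)$. Put $U^i(t)=J^i\Phi(t-y_i;w_i)$, and define $x^y$ to be the first component of $U^i$ on $[y_i-L,y_{i+1}-L]$.

By \eqref{match}, $U^{i-1}$ and $U^i$ agree at $y_i-L$. On $[y_i-L,y_i-L/5]$ both lie in the small ball around $J^iP$. Their advances differ by $O(\eta^3)$, and the derivative of $U^{i-1}$ is $o(1)$ there. Lemma \ref{l:local}(c), with $t_1=y_i-L/4$, gives
\begin{equation}\label{overlap}
U^i-U^{i-1}=o(\eta^3)\quad\text{on }[y_i-L,\,y_i-3L/4].
\end{equation}

The bounded entire solutions of \eqref{E} are the fixed points of $\cT x=K[f(x(\cdot-\tau))]$. Let $\chi_j$ be the first component of $J^j\phi'(\cdot-y_j)$, cut off continuously outside $|t-y_j|\le L$. Put
\[
e_i=y_{i+M}-y_i-\tau-s_i=O(\eta^3).
\]
We claim that
\begin{equation}\label{resid}
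\cT x^y-x^y=\sum_ie_i\chi_{i+M}+o(\eta^3).
\end{equation}

On $[y_{i+M}-L,y_{i+M+1}-L)$ let $\tilde x(t)$ be the second component of $U^i(t-\tau-s_i)$. By \eqref{layer} and \eqref{overlap},
\[
\tilde x'(t)=-\tilde x(t)+f(x^y(t-\tau))+o(\eta^3)
\]
on this interval. As $M$ is odd, $\tilde x(t)$ is also the first component of $J^{i+M}\Phi(t-y_{i+M}+e_i;w_i)$. With $w_{i+M}-w_i=O(\eta^4)$, this gives
\[
\tilde x=x^y+\sum_ie_i\chi_{i+M}+o(\eta^3).
\]
In particular the jumps of $\tilde x$ are $o(\eta^3)$. Variation of constants yields $\tilde x=\cT x^y+o(\eta^3)$, and \eqref{resid} follows.

\medskip
{\it Step 4:} Reduction to the positions of the layers.

For $g\in C_b$ let $\rho_j(g)=g(y_j)/\chi_j(y_j)$ and $Qg=g-\sum_j\rho_j(g)\chi_j$. Put $B=Q\,D\cT(x^y)$. We show that $\|B^{2k_0}\|\le1/2$.

Fix $t$, and let $y_j$ be the point nearest to $t$. The value $(B^{2k_0}g)(t)$ is a finite sum of iterated integrals with exponentially decaying kernels. Restricting each integration to length $\sqrt L$ changes it by $o(1)\|g\|$. After this restriction, the $k$th factor involves only times far from all $y_i$ with $i\ne j-kM$. At these times $x^y$ is within $o(1)$ of one component of $\phi(\cdot-y_{j-kM})$, and the two components alternate with $k$. Moreover $y_i-y_{i-M}=\tau+s_0+o(1)$. So, up to $o(1)\|g\|$, we obtain one of the operators of Proposition \ref{p:gap}(i), applied to a translate of $g$. This proves the bound.

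Thus $(I-B)^{-1}$ is uniformly bounded. By \eqref{resid}, $Q(\cT x^y-x^y)=o(\eta^3)$. The contraction principle shows that
\[
\psi=Q\big(\cT(x^y+\psi)-x^y\big)
\]
has a unique solution $\psi^y$ in a fixed small ball, and that $\|\psi^y\|=o(\eta^3)$. By uniqueness and the Arzel\`a--Ascoli theorem, $y\mapsto\psi^y$ is continuous from the product topology to the compact-open topology.

The function $x^y+\psi^y$ solves \eqref{E} if $\rho_j(\cT(x^y+\psi^y)-x^y)=0$ for all $j$. By \eqref{resid} and \eqref{speed}, these equations have the form
\begin{equation}\label{reduced}
y_{i+M}-y_i-\tau-s_*=\eta^3\big(\kappa_1d_i^2+\kappa_2d_{i-1}+\mathcal R_i(y)\big)\qquad(i\in\Z).
\end{equation}
Each $\mathcal R_i$ is continuous, and $\mathcal R_i=o(1)$ uniformly in $i$ and in admissible $y$.

\medskip
{\it Step 5:} Solving the reduced equations.

For $Y\in\R^M$ put $d_j=Y_j-Y_{j-1}$ for $j\ge2$, and $d_1=Y_1-Y_M+\Sigma$. Let $W_j(d)=\kappa_1d_j^2+\kappa_2d_{j-1}$, with indices modulo $M$. If $Y'=W(d)+e$, then
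\[
d'=G(d)+\Delta e,\qquad\sum d_j=\Sigma,
\]
where $(\Delta e)_j=e_j-e_{j-1}$ and $G=\Delta W$. The substitution $X_k=(\kappa_1/\kappa_2)d_{-k}$, with time $\kappa_2t$, turns $d'=G(d)$ into \eqref{L}. By (H) and the persistence of hyperbolic sets, $d'=G(d)$ has a horseshoe for all $\Sigma$ in some interval. The estimates below are uniform in $\Sigma$. Choose $R$ larger than $1+\max(|d|,|W(d)|)$ on these horseshoes.

Let $\gamma(\theta)$ be an orbit in the horseshoe. Consider the operator
\[
(\zeta,h)\mapsto\zeta'-DG(\gamma)\zeta-hG(\gamma),
\]
where $h$ is scalar and $\zeta(\theta)$ lies in the sum of the stable and unstable spaces. By hyperbolicity it is invertible on bounded continuous functions, with an exponentially decaying Green's function. So, for a small fixed $\eps$ and each $e\in C_b(\R,\R^M)$ with $\|e\|\le\eps$, there is a unique pair $(\zeta,h)=O(\eps)$ such that $d=\gamma+\zeta$ solves
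\[
\frac{d}{d\theta}\,d=(1+h)\big(G(d)+\Delta e\big).
\]
This pair depends continuously on $e$ in the compact-open topology.

Introduce the time $t(\theta)=\int_0^\theta(1+h)$. Let $Y(t)$ be the solution of $Y'=W(d)+e$ that has the differences $d$ and satisfies $Y_1(0)=0$. Define
\[
y_{kM+j}=k(\tau+s_*)+jD_*+\eta Y_j(k\eta^2)\qquad(k\in\Z,\ 1\le j\le M).
\]
By \eqref{tau}, this sequence is admissible, and its numbers $d_{kM+j}$ equal $d_j(k\eta^2)+O(\eta^2)$. Therefore \eqref{reduced} takes the form
\begin{equation}\label{mean}
\eta^{-2}\int_{k\eta^2}^{(k+1)\eta^2}e\,dt=\tilde{\mathcal R}_k(e)\qquad(k\in\Z),
\end{equation}
where $\tilde{\mathcal R}_k$ is continuous and uniformly $o(1)$.

Let $b$ be a Lipschitz function with support in $[0,1]$ and integral 1. The map
\[
e\mapsto\sum_kb\big(\eta^{-2}t(\cdot)-k\big)\,\tilde{\mathcal R}_k(e)
\]
is continuous. For small $\eta$ it sends the convex set $\{e:\|e\|\le\eps,\ \operatorname{Lip}e\le\eta^{-2}\}$ into itself. This set is compact in the compact-open topology. The Schauder--Tychonoff theorem gives a fixed point, and the fixed point satisfies \eqref{mean}. So every orbit $\gamma$ of the horseshoe yields an entire solution $x=x^y+\psi^y$ of \eqref{E} with values in $I$.

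\medskip
{\it Step 6:} Entropy.

Take $2^k$ orbits $\gamma$ with different first $k$ symbols. The horseshoe is expansive. Hence, if $\eps$ is small, any two of the resulting paths $d(t)$ differ by at least a fixed $\delta>0$ at some $t\in[0,Ck]$. So the sequences $y,\tilde y$ have gaps differing by at least $\delta\eta/2$ at some index $1\le i\le C'k$, where $C'$ does not depend on $k$.

Near $y_i$, the solution $x$ equals the first component of $J^i\Phi(\cdot-y_i;w_*)$ up to $o(\eta)$. The derivative of this component at $y_i$ is bounded away from zero. Also $y_1=\tilde y_1$. Suppose that $|x-\tilde x|\le c\eta$ on the time interval containing the layers in question. Induction on $i$ then gives $|y_i-\tilde y_i|\le Cc\eta$, which is a contradiction for small $c$.

Thus there are $2^k$ solutions that are $c\eta$-separated on a time interval of length $O(k)$. The segments of the entire solutions with values in $I$ form a compact invariant set, and the entropy on this set is positive. As $\Sigma$ and $\bar D$ vary, the delays \eqref{tau} fill a sequence of intervals tending to infinity.
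\end{proof}

\subsection{Examples}

\begin{proof}[Proof of Theorem \ref{thm:proto} from Theorem \ref{thm:main}]
Both functions \eqref{proto} have a single critical point $\xi_c$, and $f(\xi)/\xi$ is strictly decreasing. Put $\rho=f(\xi_c)/\xi_c$. In the two cases we have, respectively,
\[
\rho=\frac{r(n-1)}n,\quad\frac{f(f(\xi_c))}{\xi_c}=\frac{n\rho^2}{n-1+\rho^n};\qquad\qquad
\rho=\frac re,\quad\frac{f(f(\xi_c))}{\xi_c}=\rho^2e^{1-\rho}.
\]
Let $\rho>1$. For Mackey--Glass with $n\le2$, the quotient is always greater than 1. In the remaining cases it is greater than 1 for $r<r_*$, equal to 1 at $r_*$, and less than 1 for $r>r_*$.

Assume that $n\le2$ or $r\le r_*$. Let $0<m_1\le m_2$ be the extreme values of the functions in a compact invariant set. From $x=\cT x$ we get $[m_1,m_2]\subset f([m_1,m_2])$, so $m_2\le f(\xi_c)$. If $\rho\le1$, then $f$ increases on $[m_1,m_2]$. Hence $f(m_1)\le m_1$ and $f(m_2)\ge m_2$, which forces $m_1=m_2$.

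Now let $\rho>1$. If $m_1<\xi_c$, then $f>m_1$ on $[m_1,f(\xi_c)]$, a contradiction. If $m_1=\xi_c$, then some solution has $x(0)=\xi_c$. The identity $x=\cT x$ then forces $x=f(\xi_c)$ on a left half-line, which is impossible because $f(\xi_c)$ is not an equilibrium. So $f'<0$ on $[m_1,m_2]$.

By \cite{MPS}, each $\omega$-limit set is then either a periodic orbit or consists of orbits whose limit sets are equilibria. Every recurrent point is therefore periodic or stationary. By the variational principle the entropy is zero. This proves (1) and the statement for $n\le2$.

For (2) we check (F) at $r=r_*$, with $\xi_1=\xi_c$ and $\xi_2=f(\xi_c)$. The Schwarzian derivative $Sf$ is negative on $(\xi_c,\infty)$. Indeed, in the first case, with $\varrho=n(n-1)\xi^n/((n-1)\xi^n-1)>n$,
\[
\xi^2Sf=-(\varrho-2)-\varrho(\varrho-n)-\tfrac12(\varrho-2)^2<0.
\]
In the second case, $Sf=-(\xi-1)^{-2}-\frac12(f''/f')^2<0$. Hence $(f\circ f)'$ has no local minimum in $(\xi_1,\xi_2)$. It vanishes at both endpoints. So $f\circ f$ has exactly one interior fixed point, and its derivative there exceeds 1. This is (F).

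For $r$ slightly above $r_*$ we have $f(f(\xi_c))<\xi_c$. Therefore $x_1<\xi_c$ and $\mu<0$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Property (H): a chain of Riccati equations}\label{sec4}

In Section \ref{sec5} we reduce \eqref{L} to the system
\begin{equation}\label{R}\tag{$R$}
z_i'+a_{i+1}z_{i+1}'=z_i^2-z_{i+1}^2+b_i-b_{i+1},\qquad i\in\Z/6\Z .
\end{equation}
It can be solved for the derivatives if $\prod a_i\neq1$, and it has the first integral $\sum(1+a_i)z_i$. When all $a_i=1$, the equations are those of the dressing chain of Veselov and Shabat \cite{VS}.

We use the following known fact: for some $\bar\nu\in\R^3$, the equation
\begin{equation}\label{third}
x'''=\bar\nu_0x+\bar\nu_1x'+\bar\nu_2x''+x^2
\end{equation}
has a horseshoe. Indeed, \cite{IR} proves that this family, written with a constant term in place of $\bar\nu_0x$, has Shilnikov homoclinic orbits, and these give horseshoes \cite{Sh}. The fact also follows from the symbolic dynamics found by Wilczak \cite{Wi} in the Michelson equation $x'''+x'+x^2/2=1$, together with Katok's horseshoe theorem \cite{Ka}.

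\begin{proposition}\label{p:chain}
Let $a_1=a_2=a$ and $a_3=\dots=a_6=\tilde a$, where
\begin{equation}\label{acond}
a>1>|\tilde a|,\qquad|a\tilde a|<1,\qquad a+\tilde a\neq1 .
\end{equation}
Then, for suitable $b_i$, System \eqref{R} has a horseshoe in a level set of its first integral.
\end{proposition}

\begin{proof}
For nonzero numbers $t_1,\dots,t_6$ put $b_i=-1/(4t_i^2)$. Then $z_i^0=1/(2t_i)$ is an equilibrium. Its characteristic polynomial is a multiple of
\[
\Pi(\lambda)=\prod_i(1-t_i\lambda)-\prod_i(1+a_it_i\lambda).
\]
Restriction to the level set removes one factor $\lambda$. The kernel of the linearization is spanned by $(t_i)$. Taking logarithms of the two products, we see that $\Pi=O(\lambda^4)$ if and only if
\[
P_k:=\sum_i\big(1-(-a_i)^k\big)t_i^k=0\qquad(k=1,2,3).
\]
Near such a point, $P_1,P_2,P_3$ are smoothly equivalent to the coefficients of $\lambda,\lambda^2,\lambda^3$ in $\Pi$.

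Start with $t=(\vartheta,-\vartheta,1,-1,2,-2)$, where $(a^2-1)\vartheta^2=5(1-\tilde a^2)$. Then $P_1=P_2=P_3=0$ and
\[
\Pi(\lambda)=\lambda^4\Big(5(1-a^2\tilde a^2)\vartheta^2+4(1-\tilde a^4)-4(1-a^2\tilde a^4)\vartheta^2\lambda^2\Big).
\]
By \eqref{acond}, the two nonzero roots are real. The Jacobian of $(P_1,P_2,P_3)$ with respect to $(t_3,t_4,t_5)$ is a nonzero multiple of a Vandermonde determinant. We may therefore change $t_1$ slightly, so that $t_1^3+t_2^3\neq0$, and restore $P_1=P_2=P_3=0$ by adjusting $t_3,t_4,t_5$. From $P_3=0$ and \eqref{acond} we get
\[
\sum_i(1+a_i)t_i^3=(1+a)(t_1^3+t_2^3)\Big(1-\frac{1-a+a^2}{1-\tilde a+\tilde a^2}\Big)\neq0 .
\]
The nearby equilibria are given by $z_i^2+b_i=V$, that is, by $z_i=z_i^0+t_iV-t_i^3V^2+\cdots$. Along this curve the first integral has a nondegenerate extremum at $V=0$. So $z^0$ is an equilibrium of multiplicity exactly two in its level set.

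The linearization on the three-dimensional centre manifold is a single Jordan block. For a suitable linear function $x$ of $z-z^0$, the triple $(x,x',x'')$ is therefore a coordinate system there. For $(t_3,t_4,t_5)$ near the chosen values, the flow on the centre manifold is
\[
x'''=\nu_0x+\nu_1x'+\nu_2x''+\kappa x^2+\cdots,
\]
where the dots denote the other terms of order at least two. Multiplicity two means $\kappa\neq0$. The map $(t_3,t_4,t_5)\mapsto\nu$ is a local diffeomorphism onto a neighbourhood of 0.

Choose $\nu=(\eps^3\bar\nu_0,\eps^2\bar\nu_1,\eps\bar\nu_2)$, write $x=\eps^3\tilde x/\kappa$, and use the time $\eps t$. As $\eps\to0$, the equation for $\tilde x$ converges to \eqref{third} in $C^1$ on bounded sets. Thus it has a horseshoe for small $\eps$. The centre manifold is normally hyperbolic, so this is a horseshoe in the whole level set.
\end{proof}

\section{Property (H): reduction to the chain}\label{sec5}

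The equilibria of \eqref{L} are the periodic orbits of the maps $q(x)=c-x^2$. Let $x_+$ be the positive fixed point of $q$, and put $\Lambda=q'(x_+)$. From now on $x_k=q^k(0)$ for $k\ge0$. Set
\[
T_0=1,\qquad T_k=\frac1{q'(x_1)\cdots q'(x_k)},\qquad A=\sum_{k\ge0}T_k .
\]
The series $A$ is familiar from the transversality theory of the quadratic family \cite{Ts}. For a backward orbit $x_{-1},x_{-2},\dots$ of 0, put
\[
S=1+\sum_{k\ge1}\frac1{q'(x_{-1})\cdots q'(x_{-k})}.
\]
A passage close to the critical point will contribute one equation of \eqref{R}, with coefficient $a_i=AS-1$.

\begin{lemma}\label{l:num}
There is a $c\in(1.747,1.7472)$ with $x_{24}=x_+$. For this $c$ there are two backward orbits of $0$, converging to $x_+$, whose sums $S,\tilde S$ are such that $a=AS-1$ and $\tilde a=A\tilde S-1$ satisfy \eqref{acond}.
\end{lemma}

\begin{proof}
The following values are correct to one unit in the last digit.
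\[
\begin{array}{c|cccccccc}
c&x_3&x_6&x_9&x_{12}&x_{15}&x_{18}&x_{21}&x_{24}\\\hline
1.7470&.04395&.06151&.07825&.09923&.13232&.19911&.38262&1.083\\
1.7472&.04285&.05955&.07502&.09373&.12187&.17511&.30888&0.784
\end{array}
\]
Since $x_+=0.913\ldots$, the parameter $c$ exists by continuity. For $0\le u\le0.2$, the value $q^3(u)$ increases with $u$ and decreases with $c$. Thus $x_3,\dots,x_{21}$ lie between the two rows.

Put $\pi(u)=8q(u)|q^2(u)|$ and $\sigma(u)=1-1/(2q(u))-2/\pi(u)$. Then, for $0\le j\le6$,
\[
T_{3j+3}=\frac{T_{3j}}{\pi(x_{3j})\,x_{3j+3}},\qquad T_{3j}+T_{3j+1}+T_{3j+2}=\sigma(x_{3j})T_{3j}.
\]
On $[0,0.2]$ we have $15.9<\pi<18.25$ and $0.58<\sigma<0.61$. On $[0,0.1]$ we have $\pi>17.6$. This gives the following bounds.
\[
\begin{array}{c|ccccccc}
&T_3&T_6&T_9&T_{12}&T_{15}&T_{18}&T_{21}\\\hline
\text{lower}&1.24&1.10&0.77&0.42&0.17&0.04&0\\
\text{upper}&1.33&1.27&0.97&0.59&0.28&0.10&0.02
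\end{array}
\]
Moreover $x_{22}>1.6$ and $x_{23}=-x_+$, so $0<\sum_{k\ge21}T_k<T_{21}$. Hence $2.7<A<3.5$.

For the first backward orbit take positive preimages throughout. For the second take the negative preimage at the second step only. To within $10^{-3}$, they begin with
\begin{gather*}
1.322,\quad 0.652,\quad 1.046,\quad 0.837,\quad 0.954,\quad 0.891;\\
1.322,\quad -0.652,\quad 1.549,\quad 0.445,\quad 1.141,\quad 0.778 .
\end{gather*}
The map $x\mapsto\sqrt{c-x}$ contracts $[0.7,1.15]$ into itself. So both orbits converge to $x_+$, and both series are alternating with decreasing terms from $k=5$ on. The partial sums up to $k=5$ and $k=6$ give $0.81<S<0.84$ and $0.33<\tilde S<0.37$. Therefore $1.18<a<1.95$ and $-0.11<\tilde a<0.3$, which implies \eqref{acond}.
\end{proof}

Fix this $c$. Then $\Lambda<-1$. Let $\cP:\R\to[c-c^2,c]$ be the analytic function with
\[
\cP(\Lambda\xi)=q(\cP(\xi)),\qquad\cP(0)=x_+,\qquad\cP'(0)=1.
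\]
If $\cP(\Lambda^m\xi)=0$, then $x_{-k}=\cP(\Lambda^{m-k}\xi)$ is a backward orbit of 0 converging to $x_+$. Denote its sum by $S(\xi,m)$. The next lemma lets us prescribe $\xi$ and the sum independently.

\begin{lemma}\label{l:tune}
For every $\xi^0\in\R$ there are such pairs $(\xi,m)$, with $m>0$ of either parity, for which $\xi$ is arbitrarily close to $\xi^0$ and $S(\xi,m)$ is arbitrarily close to $S$. The same holds for $\tilde S$.
\end{lemma}

\begin{proof}
The critical point lands on a repelling fixed point. So all cycles of $q$ are repelling, there are no wandering intervals, and the preimages of 0 are dense in $[c-c^2,c]$; see \cite[Chapter II]{dMvS}.

Let $\mathcal I$ be an open interval around $\xi^0$. Some iterate of $\cP(\mathcal I)$ contains 0, so a later iterate contains a one-sided neighbourhood of $x_+$. This neighbourhood meets the first backward orbit of Lemma \ref{l:num}. A further iterate therefore contains $[0,x_+]$. Finally, $q^3([0,x_+])=[x_3,c]$ has $x_+$ in its interior.

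Thus $\cP(\Lambda^l\,\cdot)-x_+$ changes sign at some $\hat\xi\in\mathcal I$, for some $l>0$. Its derivative there is not zero. Otherwise the orbit $\cP(\Lambda^j\hat\xi)$ would pass through 0, exactly once because 0 is not periodic, and $\hat\xi$ would be a local extremum.

Let $(x_{-k})$ be either orbit of Lemma \ref{l:num}. For all large $k$ there are $\xi_k\to\hat\xi$ with $\cP(\Lambda^l\xi_k)=x_{-k}$. The series $S(\xi_k,l+k)$ agrees with that of $(x_{-k})$ up to the $k$th term. The remainder is at most a constant times this term, which tends to zero.
\end{proof}

\begin{theorem}\label{thm:H}
Property (H) holds.
\end{theorem}

\begin{proof}
The horseshoe of Proposition \ref{p:chain} persists under small changes of the $a_i$ and $b_i$. By Lemmas \ref{l:num} and \ref{l:tune}, we can therefore fix six pairs $(\xi_i,m_i)$, with sums $S_i$, such that $\sum m_i$ is odd and \eqref{R} has a horseshoe for
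\[
a_i=AS_i-1,\qquad b_i=T_{23}\,\xi_{i+1}.
\]
We also have $|\prod a_i|<1$. Let $N\to\infty$ through even integers, and put $\eps^2=\Lambda^{-N}$. Constants below do not depend on $N$.

\medskip
{\it Step 1:} An approximate equilibrium.

Form a cyclic sequence $\bar X$ from six blocks. The $i$th block starts at a site $k_i$ and is
\[
0,\ x_1,\ \dots,\ x_{23},\ \cP(\Lambda^{-N}\xi_{i+1}),\ \cP(\Lambda^{-N+1}\xi_{i+1}),\ \dots,\ \cP(\Lambda^{m_{i+1}-1}\xi_{i+1}).
\]
The total length $M=144+6N+\sum m_i$ is odd. The numbers $\bar V_k=\bar X_k^2+\bar X_{k+1}$ equal $c$, except that
\begin{equation}\label{defect}
\bar V_{k_i+23}=c+\eps^2(\xi_{i+1}+o(1)).
\end{equation}
Put $p_k=2\bar X_k$ and $p_+=2x_+>1$. The $p_k$ vanish at the six sites $k_i$, and they are bounded away from zero elsewhere. Also $\sum_k|p_k-p_+|\le C$. With $X=\bar X+d$ we have
\begin{equation}\label{Vd}
V_k=\bar V_k+v_k+d_k^2,\qquad v_k=p_kd_k+d_{k+1}.
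\end{equation}
The linear part of \eqref{L} is $(\cA d)_k=v_k-v_{k+1}$. We use the maximum norm on $\R^M$.

\medskip
{\it Step 2:} The spectrum of $\cA$.

Let $\Gamma$ consist of the circle $|\lambda|=N^{-2}$ and the part of the imaginary axis outside it. We claim that
\[
\|(\lambda-\cA)^{-1}\|\le N^C\quad\text{on }\Gamma,
\]
and that exactly six eigenvalues lie inside the circle.

The equation $(\lambda-\cA)d=g$ is equivalent to the cyclic recursion
\[
\binom{v_k}{d_k}=G(p_k)\binom{v_{k+1}}{d_{k+1}}+\frac{g_k}{\lambda-p_k}\binom{p_k}{1},\qquad
G(p)=\frac1{\lambda-p}\begin{pmatrix}-p&\lambda\\-1&1\end{pmatrix}.
\]
With $\cM=G(p_1)\cdots G(p_M)$ we have
\begin{equation}\label{det}
\det(\lambda-\cA)=\det(I-\cM)\prod_k(\lambda-p_k).
\end{equation}

The eigenvalues of $G(p_+)$ are the numbers $1/\zeta$ with $(1-\zeta)(p_++\zeta)=\lambda$. For $\zeta=e^{i\theta}$, the real part of the left side is
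\[
(1-\cos\theta)(p_++1+2\cos\theta),
\]
which is positive unless $\zeta=1$. By the minimum principle, both roots satisfy $|\zeta|>1$ for imaginary $\lambda\neq0$. Near $\lambda=0$, one root is close to $-p_+$. The other is
\[
\zeta(\lambda)=1-\frac{\lambda}{p_++1}-\frac{\lambda^2}{(p_++1)^3}+O(\lambda^3).
\]
Hence $\|G(p_+)^j\|\le Ce^{-c_0j\min(1,|\lambda|^2)}$ on the imaginary axis, for some $c_0>0$. On the circle, $\|G(p_+)^j\|\le C$ for $j\le M$.

We have $\sum|p_k-p_+|\le C$, and $\|G(0)\|\le CN^2$ on $\Gamma$. So every product of at most $M$ consecutive matrices $G(p_k)$ is bounded by $N^C$ on $\Gamma$. On the part of $\Gamma$ where $|\lambda|\ge N^{-1/3}$, we get $\|\cM\|\le N^Ce^{-c_0N^{1/3}}\to0$.

Now let $\lambda\in\Gamma$ and $|\lambda|\le N^{-1/3}$. The backward orbits converge exponentially to $x_+$, and $\zeta(\lambda)^{-1}$ is a dominant simple eigenvalue of $G(p_+)$. Therefore the product over the sites strictly between $k_i$ and $k_{i+1}$ equals
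\[
\zeta(\lambda)^{-N}\,\mathbf r(\lambda)\,\mathbf s_{i+1}(\lambda)
\]
up to an exponentially small error. The column $\mathbf r$ and the rows $\mathbf s_i$ are analytic near 0 and do not depend on $N$.

At $\lambda=0$ the recursion keeps $v$ constant and reads $d_k=(v-d_{k+1})/p_k$. Solving it along the critical orbit gives $d_{k_i+1}=(1-A)v$. Starting instead from $(v,d)=(0,1)$ at $k_i$, the relation $v_k=v_{k+1}+\lambda d_k$ gives the limit $v=(S_i-1)\lambda+O(\lambda^2)$. So we may take
\[
\mathbf r(0)=\binom1{1-A},\qquad\mathbf s_i(\lambda)=\big(1+O(\lambda),\ (S_i-1)\lambda+O(\lambda^2)\big).
\]
Since $G(0)(v,d)^{\mathsf T}=(d,(d-v)/\lambda)^{\mathsf T}$, we find
\[
\mathbf s_iG(0)\mathbf r=1-A-A(S_i-1)+O(\lambda)=-a_i+O(\lambda).
\]
Consequently
\[
\det(I-\cM)=1-\zeta(\lambda)^{-6N}\prod a_i+o(1).
\]
Here $|\zeta(\lambda)^{-6N}|\le1+o(1)$ and $|\prod a_i|<1$.

Thus $\det(I-\cM)$ is bounded away from zero on $\Gamma$, which gives the resolvent bound. Its winding number along the circle is zero. By \eqref{det}, the circle contains exactly six eigenvalues.

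Let $\mathsf P$ be the spectral projection of these eigenvalues. Then $\|\mathsf P\|\le N^C$. On $\ker\mathsf P$, the maximum principle extends the resolvent bound to the whole imaginary axis, and hence to a strip of width $N^{-C}$. Since $\|\cA\|\le C$, contour integration gives an exponential dichotomy on $\ker\mathsf P$, with constant $N^C$ and rate $N^{-C}$.

\medskip
{\it Step 3:} The slow manifold.

Define $\mathsf e^i\in\R^M$ by
\[
\mathsf e^i_{k_i}=1,\qquad\mathsf e^i_k=\mathsf e^i_{k+1}/q'(\bar X_k)\quad(k_{i-1}+24\le k<k_i),
\]
and by zero elsewhere. These vectors have disjoint supports. They satisfy $\cA\mathsf e^i=O(\eps^2)$ and $\sum_k\mathsf e^i_k=S_i+o(1)$. By Step 2, $\mathsf P\mathsf e^i=\mathsf e^i+O(\eps^2N^C)$. So the $\mathsf P\mathsf e^i$ form a basis of the range of $\mathsf P$, and $\|\cA\mathsf P\|\le\eps^2N^C$.

With $d=\eps u$, System \eqref{L} becomes $u'=\cA u+O(\eps)$, where the remainder is $O(\eps)$ in $C^1$ on bounded sets. The number $\eps$ is exponentially small in $N$, while all constants in Step 2 are polynomial in $N$. Cut off the remainder outside a large fixed ball. The Lyapunov--Perron construction of centre manifolds then gives a normally hyperbolic, locally invariant manifold
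\begin{equation}\label{slow}
d=\eps\Big(\sum_iz_i\mathsf e^i+h(z)\Big),\qquad\|h\|_{C^1}\le\eps N^C,
\end{equation}
over any prescribed ball of values $z\in\R^6$.

\medskip
{\it Step 4:} The flow on the slow manifold.

Let $\mathsf l^i_{k_i+j}=T_j$ for $0\le j\le N$, and let $\mathsf l^i$ be zero elsewhere. In the sum $\mathsf l^i\cdot v$, the coefficient of $d_{k_i}$ vanishes. For $1\le j\le N$, the coefficient of $d_{k_i+j}$ is $2T_j(\bar X_{k_i+j}-x_j)$. This is $O(\eps^2)$, because $|T_j|\le C|\Lambda|^{-j}$ and $|\bar X_{k_i+j}-x_j|\le C|\Lambda|^{j-N}$. The last coefficient is $T_N=O(\eps^2)$. So $\mathsf l^i\cdot v=O(N\eps^2\|d\|)$.

Also $|\mathsf e^{i+1}_{k_i+j}|\le C|\Lambda|^{j-N}$ for $j\le N$. On the manifold \eqref{slow}, equations \eqref{defect} and \eqref{Vd} now give
\begin{equation}\label{lV}
\mathsf l^i\cdot V=c\sum_{j=0}^NT_j+\eps^2\big(z_i^2+b_i+o(1)\big),
\end{equation}
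where the error tends to zero in $C^1$.

Define
\[
\mathsf w^i_k=\sum_{k_i\le j\le k}(\mathsf l^i_j-\mathsf l^{i+1}_j)\qquad(k_i\le k<k_{i+2}),
\]
and let $\mathsf w^i$ be zero elsewhere. Summation by parts in \eqref{L} yields
\[
\mathsf w^i\cdot d'=(\mathsf l^i-\mathsf l^{i+1})\cdot V .
\]
Furthermore, $\mathsf w^i\cdot\mathsf e^i=1$. The entries $\mathsf w^i_k$ are close to $A$ in the last part of the $i$th block, and close to $A-1$ at $k_{i+1}$. So
\[
\mathsf w^i\cdot\mathsf e^{i+1}=AS_{i+1}-1+o(1)=a_{i+1}+o(1).
\]
The other products $\mathsf w^i\cdot\mathsf e^j$ are $o(1)$. Together with \eqref{lV}, this shows that, in the time $\eps t$, the flow on \eqref{slow} converges to \eqref{R} in $C^1$.

On the same manifold, the first integral $\eps^{-1}A\sum d_k$ converges in $C^1$ to $A\sum S_iz_i=\sum(1+a_i)z_i$. The horseshoe of \eqref{R} therefore persists in a level set for large $N$. By normal hyperbolicity, it is a horseshoe of \eqref{L} in a hyperplane $\sum X_k=\mathrm{const}$. Since $M$ is odd, (H) holds.
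\end{proof}

Theorems \ref{thm:red} and \ref{thm:H} prove Theorem \ref{thm:main}, and with it Theorem \ref{thm:proto}.

\begin{thebibliography}{99}\small

\bibitem{BKV} F.~A. Bartha, T. Krisztin, A. V\'igh, Stable periodic orbits for the Mackey--Glass equation, J. Differential Equations 296 (2021), 15--49.

\bibitem{BK} G. Benedek, T. Krisztin, Connecting orbits for delay differential equations with unimodal feedback, arXiv:2510.04505.

\bibitem{BKS} G. Benedek, T. Krisztin, R. Szczelina, Stable periodic orbits for delay differential equations with unimodal feedback, arXiv:2407.18016.

\bibitem{CP} J. Carr, R.~L. Pego, Metastable patterns in solutions of $u_t=\epsilon^2u_{xx}-f(u)$, Comm. Pure Appl. Math. 42 (1989), 523--576.

\bibitem{CLM} S.-N. Chow, X.-B. Lin, J. Mallet-Paret, Transition layers for singularly perturbed delay differential equations with monotone nonlinearities, J. Dynam. Differential Equations 1 (1989), 3--43.

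\bibitem{GMP} C. Grotta-Ragazzo, C.~P. Malta, K. Pakdaman, Metastable periodic patterns in singularly perturbed delayed equations, J. Dynam. Differential Equations 22 (2010), 203--252.

\bibitem{GBN} W.~S.~C. Gurney, S.~P. Blythe, R.~M. Nisbet, Nicholson's blowflies revisited, Nature 287 (1980), 17--21.

\bibitem{HLM} O. H\'enot, J.-P. Lessard, J.~D. Mireles James, The Mackey--Glass equation is chaotic, arXiv:2612.30419.

\bibitem{IR} S. Ib\'a\~nez, J.~A. Rodr\'iguez, Shil'nikov configurations in any generic unfolding of the codimension-three nilpotent singularity on $\R^3$, J. Differential Equations 208 (2005), 147--175.

\bibitem{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem{LW} B. Lani-Wayda, Erratic solutions of simple delay equations, Trans. Amer. Math. Soc. 351 (1999), 901--945.

\bibitem{Lin} X.-B. Lin, Using Melnikov's method to solve Silnikov's problems, Proc. Roy. Soc. Edinburgh A 116 (1990), 295--325.

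\bibitem{LR} E. Liz, G. R\"ost, On the global attractor of delay differential equations with unimodal feedback, Discrete Contin. Dyn. Syst. 24 (2009), 1215--1224.

\bibitem{MG} M.~C. Mackey, L. Glass, Oscillation and chaos in physiological control systems, Science 197 (1977), 287--289.

\bibitem{MPN} J. Mallet-Paret, R.~D. Nussbaum, Global continuation and asymptotic behaviour for periodic solutions of a differential-delay equation, Ann. Mat. Pura Appl. 145 (1986), 33--128.

\bibitem{MPS} J. Mallet-Paret, G.~R. Sell, The Poincar\'e--Bendixson theorem for monotone cyclic feedback systems with delay, J. Differential Equations 125 (1996), 441--489.

\bibitem{dMvS} W. de Melo, S. van Strien, One-Dimensional Dynamics, Springer, 1993.

\bibitem{Ni} M. Nizette, Front dynamics in a delayed-feedback system with external forcing, Physica D 183 (2003), 220--244.

\bibitem{RW} G. R\"ost, J. Wu, Domain-decomposition method for the global dynamics of delay differential equations with unimodal feedback, Proc. R. Soc. A 463 (2007), 2655--2669.

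\bibitem{Sh} L.~P. Shilnikov, A case of the existence of a countable number of periodic motions, Soviet Math. Dokl. 6 (1965), 163--166.

\bibitem{Ts} M. Tsujii, A simple proof for monotonicity of entropy in the quadratic family, Ergodic Theory Dynam. Systems 20 (2000), 925--933.

\bibitem{TZ} D. Turaev, S. Zelik, Analytical proof of space-time chaos in Ginzburg--Landau equations, arXiv:1002.3406.

\bibitem{VS} A.~P. Veselov, A.~B. Shabat, Dressing chains and the spectral theory of the Schr\"odinger operator, Funct. Anal. Appl. 27 (1993), 81--96.

\bibitem{Wa} H.-O. Walther, The impact on mathematics of the paper ``Oscillation and Chaos in Physiological Control Systems'' by Mackey and Glass in Science, 1977, arXiv:2001.09010.

\bibitem{Wi} D. Wilczak, Chaos in the Kuramoto--Sivashinsky equations---a computer-assisted proof, J. Differential Equations 194 (2003), 433--459.

\end{thebibliography}

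\end{document}
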